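\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cc}{\mathrm{c}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\BD}{\mathbb D}
\newcommand{\CO}{\mathcal O}
\newcommand{\CI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\sS}{\mathsf S}
\newcommand{\sI}{\mathsf I}
\newcommand{\sV}{\mathsf V}
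\newcommand{\sF}{\mathsf F}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\QG}{\mathsf{QG}}
\newcommand{\ft}{\mathfrak t}

\begin{document}

\title{Universality of the quantum cohomology of $\Hilb_n(S)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mirror formula for the Hilbert schemes of points of an arbitrary smooth projective surface. It computes all genus $0$ Gromov--Witten invariants, in all curve classes, from the cohomology ring, the canonical class and the Seiberg--Witten invariants of the surface. For surfaces with ample canonical class and at least two points, this completes the determination of the cohomological field theory in all genera.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Fix a smooth connected complex projective surface $S$ and an integer $n\geq1$, and write
\[
X=\Hilb_n(S),\qquad H=H^*(X,\BQ).
\]
Nesterov and Tseng \cite{NT} showed that, in the curve classes contracted by the Hilbert--Chow morphism, the Gromov--Witten classes of $X$ are universal expressions in the characteristic numbers of $S$. A curve in any other class sweeps out a curve on $S$. We show that in genus $0$ these curves contribute only through the Seiberg--Witten invariants of $S$, and we give a formula for their contribution. There is no hypothesis on $p_g(S)$, $b_1(S)$ or $K_S$.

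Let $S_\beta$ be the Hilbert scheme of effective divisors of class $\beta$. The formula is based on the $H$-valued series
\begin{equation}\label{eq:I}
I(\tau,z)=\sum_{\mathbf n,\boldsymbol\beta}Q^\beta q^d\;
\mathrm{pr}_*\Bigg(\frac{e^{\tau(F)/z}}{\mathrm e(N)}
\prod_{j=1}^r\cc_{n_{j-1}+n_j}(\mathsf{CO}_j)\cap
\prod_{j=0}^r[\Hilb_{n_j}(S)]\times\prod_{j=1}^r[S_{\beta_j}]^\vir\Bigg).
\end{equation}
Here $\mathrm{pr}$ is the projection to $\Hilb_{n_r}(S)=X$, and $F$, $N$, $\mathsf{CO}_j$ are the tautological $K$-classes written out in Definition \ref{def:I}. There is one variable $\tau_i$ for each element $\phi_i$ of a basis of $H$. Let $\sS(u,z)$ be the fundamental solution \eqref{eq:S} of the big quantum differential equation of $X$.

\begin{thm}\label{main}
Let $\sI$ be the matrix with columns $\sI\phi_i=z\partial_{\tau_i}I$. Consider its unique factorization
\[
\sI=\sI_-\,\sI_+,
\]
in which $\sI_-=1+O(z^{-1})$ and $\sI_+$ has no negative powers of $z$. Define $u(\tau)$ by $\sI_-(1)=1+u(\tau)/z+O(z^{-2})$. Then $\tau\mapsto u(\tau)$ is an invertible change of variables, and
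\[
\sI_-=\sS(u(\tau),z).
\]
\end{thm}

Each coefficient of \eqref{eq:I} is a finite sum, and each coefficient of $\sI_-$ is obtained from finitely many of them. Theorem \ref{main} thus gives an algorithmic solution, for all projective surfaces, to the problem of determining the quantum cohomology of $\Hilb_n(S)$, stated as \cite[Problem 1]{OPi}. A presentation of the ring is given in Corollary \ref{presentation}.

\begin{cor}\label{universality}
The genus $0$ descendent invariants of $\Hilb_n(S)$ with Nakajima insertions are computed, by a procedure independent of $S$, from the oriented ring $H^*(S,\BZ)$, the class $K_S$ and the Seiberg--Witten invariants \eqref{eq:SW}.

In particular, they are preserved by every orientation-preserving diffeomorphism of surfaces which respects the canonical $\mathrm{spin}^c$ structures and, if $p_g=0$, the components of the positive cones containing the K\"ahler classes.
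\end{cor}

For minimal surfaces of general type the Seiberg--Witten invariants can be eliminated from the statement.

\begin{cor}\label{generaltype}
Among minimal surfaces of general type, the genus $0$ Gromov--Witten theory of $\Hilb_n(S)$ depends only on the oriented ring $H^*(S,\BZ)$ and on $K_S$. Among surfaces with $K_S$ ample, and for $n\geq2$, the same holds for the cohomological field theory in all genera and all curve classes.
\end{cor}

We do not determine the non-extremal invariants of positive genus for the remaining surfaces.

\subsection{Seiberg--Witten invariants}
For $\beta\in H^2(S,\BZ)$, the scheme $S_\beta$ has a virtual class of dimension $\beta(\beta-K_S)/2$, constructed in \cite{DKO}. Let $\cD\subset S\times S_\beta$ be the universal divisor and $\{e_a\}$ a basis of $H^1(S,\BQ)$. Write
\[
\cc_1(\CO(\cD))=\beta\otimes1+\sum_ae_a\otimes\xi_a+1\otimes h.
\]
The numbers
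\begin{equation}\label{eq:SW}
\int_{[S_\beta]^\vir}h^k\,\xi_{a_1}\cdots\xi_{a_l}
\end{equation}
are the Poincar\'e invariants of $S$. By \cite{DKO} and \cite[Theorem 1.1]{ChK}, they equal the Seiberg--Witten invariants of the underlying four-manifold. If $p_g=0$, these are taken in the chamber of large K\"ahler perturbations. The same two papers compute them.

\subsection{Gromov--Witten theory in all curve classes}
A map $f\colon C\to X$ corresponds to a subscheme $Z\subset S\times C$. Its \emph{degree} is
\[
\delta=(\beta,d),\qquad \beta=\mathrm{pr}_{S*}[Z],\qquad d=\int_Cf^*D,\qquad D=\cc_1(\CO^{[n]}),
\]
and we abbreviate $Q^\delta=Q^\beta q^d$. The extremal classes are those with $\beta=0$. The group $H^2(X,\BQ)$ is spanned by $D$, the classes induced from $H^2(S,\BQ)$, and products of classes of degree one. The latter vanish on rational curves, so in genus $0$ the degree determines the class in $H_2(X,\BQ)$.

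For $u,\phi\in H$, set
\begin{equation}\label{eq:S}
\sS(u,z)\phi=\phi+\sum_{(k,\delta)\neq(0,0)}\frac{Q^\delta}{k!}\,
\ev_{0*}\Bigg(\frac{\ev_1^*\phi\,\prod_{i=2}^{k+1}\ev_i^*u}{z-\psi_0}\cap[\Mbar_{0,k+2}(X,\delta)]^\vir\Bigg).
\end{equation}
Denote the big quantum product by $\star_u$ and the Poincar\'e pairing by $(\,,\,)$. We will use the standard identities
\begin{equation}\label{eq:Sprop}
\begin{gathered}
\sS(u,z)1=1+u/z+O(z^{-2}),\qquad z\partial_\phi\sS=\sS\circ(\phi\,\star_u),\\
(\sS(u,z)\phi,\sS(u,-z)\phi')=(\phi,\phi').
\end{gathered}
\end{equation}
The operator $\sS$ determines all genus $0$ descendent invariants \cite{Gi2}. Throughout, variables dual to odd classes are odd, and formulas are read with the Koszul sign rule.

\subsection{Previous work}
\subsubsection{Quasi-projective case}
Okounkov and Pandharipande \cite{OPa} computed the equivariant quantum cohomology of $\Hilb_n(\BC^2)$, and Pandharipande and Tseng \cite{PT} extended this to all genera. Maulik and Oblomkov \cite{MO} found the divisor operators for the $A_r$ surfaces. These computations rest on a holomorphic symplectic form and a torus action.

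\subsubsection{Projective case}
The universality of classical tautological integrals is due to Ellingsrud, G\"ottsche and Lehn \cite{EGL}. For arbitrary $S$, the extremal Gromov--Witten theory is determined in \cite{N1,NT}. In other curve classes, the results in the literature concern particular surfaces. They include $\Hilb_2(\BP^2)$ \cite{Gr}, the reduced theory for K3 surfaces \cite{Ob}, and the divisor operators for elliptic surfaces with $p_g>0$ \cite{OPi}. Reduced invariants are not considered here.

\subsubsection{Methods}
Nesterov \cite{N2} identified quasimaps to $\Hilb_n(S)$ with subschemes of $S\times C$, and the small $I$-function with a Donaldson--Thomas vertex. For $b_1(S)=0$ he also proved a wall-crossing formula, by the method of Zhou \cite{Z}. We evaluate the vertex with the comparison theorem of Gholampour and Thomas \cite{GT} for the nested Hilbert schemes of \cite{GSY}. Seiberg--Witten invariants enter Vafa--Witten theory in the same way in \cite{GT}.

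Two further steps are needed. Lemma \ref{closed} removes the hypothesis on $b_1$. Since $H$ is in general not generated by divisors, we must also deform the vertex by arbitrary tautological classes, and Proposition \ref{cone} shows that the deformed vertex still solves the quantum differential equation. Its proof adapts Givental's polynomiality argument \cite{Gi1}, in the quasimap form of \cite{CK1}. The deformation is modelled on the big $I$-functions of \cite{CK2}, and the use of Birkhoff factorization goes back to \cite{CG}.

\section{The mirror theorem}

\subsection{$I$-functions}
Let $\BD$ be the free supercommutative $\BQ$-algebra on symbols $\ch_k(\gamma)$, $k\geq2$, which are linear in $\gamma\in H^*(S,\BQ)$ and have the parity of $\gamma$. A perfect complex $F$ on $S\times B$, possibly equivariant, defines a ring homomorphism
\[
\BD\to H^*(B),\qquad a\mapsto a(F),\qquad \ch_k(\gamma)\mapsto\int_S\gamma\cdot\ch_k(F).
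\]
Let $\CI_m$ be the universal ideal on $S\times\Hilb_m(S)$. By \cite{LQW}, the map $a\mapsto a(\CI_n)$ is onto $H$. Choose $a_1,\dots,a_b\in\BD$ of pure parity such that the classes $\phi_i=a_i(\CI_n)$ form a basis of $H$, and put
\[
\tau=\sum_i\tau_ia_i.
\]

Let $\ft$ be the standard character of $\BC^*$, with $\cc_1(\ft)=z$. For classes $A,A'$ on $S\times B$, we denote by $\chi(A,A')\in K(B)$ the pushforward of $A^\vee\otimes A'$. The dual inverts $\ft$.

\begin{defn}\label{def:I}
The sum in \eqref{eq:I} runs over $r\geq0$, integers $n_0,\dots,n_r\geq0$ with $n_r=n$, and classes $\beta_1,\dots,\beta_r\in H^2(S,\BZ)$ which are effective or zero. If $\beta_j=0$, we require $n_{j-1}\geq n_j$, with strict inequality for $j=r$. On
\[
S\times B,\qquad B=\prod_{j=0}^r\Hilb_{n_j}(S)\times\prod_{j=1}^rS_{\beta_j},
\]
let $\cD_j$ be the universal divisor pulled back from $S\times S_{\beta_j}$, and set
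\[
E_j=\CI_{n_j}(-\cD_{j+1}-\dots-\cD_r),\qquad
G=\sum_{j=0}^{r-1}(E_r-E_j)\,\ft^{-j},\qquad
F=E_r-(1-\ft^{-1})G.
\]
The Carlsson--Okounkov classes are
\[
\mathsf{CO}_j=\chi(\CO,\CO(\cD_j))-\chi(E_{j-1},E_j).
\]
The class $N$ is the part of nonzero $\ft$-weight of
\begin{equation}\label{eq:vertex}
\chi(E_r,G)-\ft\,\chi(G,E_r)-(1-\ft)\,\chi(G,G),
\end{equation}
and $\mathrm e(N)\in H^*(B)[z^{\pm}]$ is its equivariant Euler class. Finally, with $\alpha_j=\beta_{j+1}+\dots+\beta_r$,
\begin{equation}\label{eq:degree}
\beta=\sum_{j=1}^rj\beta_j,\qquad
d=\sum_{j=0}^{r-1}\Big(n_j-n-\tfrac12\alpha_j(\alpha_j+K_S)\Big).
\end{equation}
\end{defn}

The term with $r=0$ is $e^{\tau(\CI_n)/z}$. Only finitely many terms have a given degree. Indeed, $\beta$ leaves finitely many choices for the nonzero $\beta_j$ and their positions, and every $j<r$ with $\alpha_j=0$ adds at least $1$ to $d$.

\subsection{Quasimaps}
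Let $C$ be a marked prestable curve of genus $0$. Call a one-dimensional subscheme $Z\subset S\times C$ \emph{admissible} if it is flat of degree $n$ over a dense open subset of $C$ containing the nodes and markings. The points over which it is not flat are its \emph{base points}. Its degree is
\[
\delta=\big(\mathrm{pr}_{S*}[Z],\ \chi(\CO_Z)-n\big).
\]
This extends the degree of a map, and it is additive over the components of $C$.

For $C=\BP^1$ and fixed $\beta$, the integer $d$ is bounded below. If $\beta=0$, then $d>0$ unless $Z$ is pulled back from $S$. This is because $D$ is ample on the fibres of the Hilbert--Chow morphism, and $\CO_Z$ differs from its flat quotient by a sheaf of finite length. Hence, in the semigroup generated by the degrees, each element is a sum of nonzero elements in finitely many ways. Let $\Lambda$ be the completed semigroup ring over $\BQ$, and $\Lambda_+$ its maximal ideal.

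Admissible subschemes of degree $\delta$ form an open substack $\mathfrak Q_\delta$ of a relative Hilbert scheme, of finite type over the stack of marked prestable curves. Consider the universal family
\[
S\times\cC\xrightarrow{\ p\ }\cC\xrightarrow{\ \pi\ }\mathfrak Q_\delta .
\]
The universal ideal $\CI$ is flat over $\cC$. This can be checked on fibres, where $\CO_Z$ is flat near the nodes and $\CI_Z$ is torsion free over the smooth locus. Put
\[
\mathcal T=Rp_*R\mathcal Hom(\CI,\CI)_0[1].
\]
The complex $R\pi_*\mathcal T$ is dual to the usual perfect obstruction theory of relative Donaldson--Thomas theory, taken over the stack of curves \cite{LW,MPT}. Away from the base points, $\mathcal T$ is the pullback of $T_X$. In particular, for $C=C_1\cup C_2$, the normalization sequence gives the triangle
\begin{equation}\label{eq:split}
R\Gamma(C,\mathcal T)\to R\Gamma(C_1,\mathcal T)\oplus R\Gamma(C_2,\mathcal T)\to\ev^*T_X,
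\end{equation}
through which virtual classes split at nodes.

\begin{lem}\label{closed}
For each $\delta$, there are a Grassmannian $\Gr\supset X$ and a closed immersion of $\mathfrak Q_\delta$ into the stack of prestable quasimaps to $\Gr$. It preserves the underlying marked curve and the set of base points.
\end{lem}

\begin{proof}
The degree of $Z$ on a component of $C$ is one of the finitely many summands of $\delta$. So the sheaves $\CI_Z|_{S\times x}$, for $x\in C$, form a bounded family. Choose an ample $L$ such that these sheaves, the ideals parametrized by $X$, and $\CO_S$ become globally generated and without higher cohomology after twisting by $L$. We may assume that $X$ embeds in the Grassmannian $\Gr$ of rank $n$ quotients of $W=H^0(S,L)$.

For a family of admissible subschemes, $\mathcal K=p_*(\CI_Z\otimes L)$ is a vector bundle compatible with base change. The map $\mathcal K\to W\otimes\CO_\cC$ is a subbundle of corank $n$ wherever $Z$ is flat. It is thus a prestable quasimap to $\Gr$, of degree $d+L\cdot\beta$. We recover $\CI_Z$ as the image of $p^*\mathcal K\otimes L^{-1}\to\CO$, so the construction is a monomorphism. If $\mathcal K$ is a subbundle near $x\in C$, the resulting map to $\Gr$ lands in $X$, because it does so generically. The pullback of $\CI_n$ is again the image of $p^*\mathcal K\otimes L^{-1}$, so $Z$ is flat near $x$. Hence the base points agree.

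It remains to check the valuative criterion. Let $(\cC,\mathcal K)$ be a prestable quasimap over a discrete valuation ring $A$, whose generic fibre comes from $Z_\eta$. Let $U\subset\cC$ be the complement of the base points. The map $U\to\Gr$ factors through $X$ on the generic fibre, hence everywhere. It defines a subscheme of $S\times U$ which is flat over $U$. The flat closure $Z\subset S\times\cC$ of $Z_\eta$ must agree with this subscheme over $U$, so $Z$ is admissible of degree $\delta$. The subsheaves $\mathcal K$ and $p_*(\CI_Z\otimes L)$ of $W\otimes\CO_\cC$ have $A$-flat quotients and the same generic fibre, so they coincide. The monomorphism is therefore proper, hence a closed immersion.
\end{proof}

By Lemma \ref{closed}, every proper Deligne--Mumford stack of genus $0$ quasimaps to $\Gr$ cuts out a proper Deligne--Mumford stack of admissible subschemes. Stable maps give $\Mbar_{0,k}(X,\delta)$ with its usual virtual class. We need two further cases, both from \cite{CKM}.
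\begin{itemize}
\item The space $\sQ_k(\delta)$ of $0^+$-stable quasimaps. Each component of $C$ has at least two special points, and at least three if its degree is zero.
\item The graph space $\QG_k(\delta)$. The curve carries a map $\varphi\colon C\to\BP^1$ of degree one, and the preceding condition is imposed on the contracted components.
\end{itemize}

Let $\BC^*$ act on $\BP^1$ with $T_0\BP^1=\ft$. Denote by $\sF_\delta\subset\QG_0(\delta)$ the part of the fixed locus where $Z$ is flat over $\BP^1\setminus\{0\}$. It has a virtual class and a virtual normal bundle $N^\vir$ by \cite{GP}. Define the \emph{vertex}
\[
\sV(\tau,z)=\sum_\delta Q^\delta\,\ev_{\infty*}\Bigg(\frac{e^{\tau(\CI|_{S\times0})/z}}{\mathrm e(N^\vir)}\cap[\sF_\delta]^\vir\Bigg).
\]

\subsection{Wall-crossing}
We write $\langle\,\cdots\rangle^{0^+}_\delta$ for descendent integrals over $\sQ_k(\delta)$, and $\langle\,\cdots\rangle_\delta$ for genus $0$ Gromov--Witten invariants. For $\delta\neq0$, let $\mu_\delta(z)\in H[z]$ be the polynomial part of the $Q^\delta$-coefficient of $z\sV(0,z)$.

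\begin{thm}[\cite{Z,N2}]\label{wall}
Let $k\geq2$ and $(k,\delta)\neq(2,0)$. For $\lambda_1,\dots,\lambda_k\in H[\psi]$,
\[
\langle\lambda_1,\dots,\lambda_k\rangle^{0^+}_\delta
=\sum_{m\geq0}\frac1{m!}\sum_{\substack{\delta_0+\dots+\delta_m=\delta\\ \delta_1,\dots,\delta_m\neq0}}
\big\langle\lambda_1,\dots,\lambda_k,\mu_{\delta_1}(-\psi),\dots,\mu_{\delta_m}(-\psi)\big\rangle_{\delta_0}.
\]
\end{thm}

\begin{proof}
For $b_1(S)=0$ this is \cite[Theorem C]{N2}. Lemma \ref{closed} makes Zhou's proof available for every $S$, as follows.

For each wall in the space of $\epsilon$-stabilities, \cite[Sections 4 and 5]{Z} construct a proper master space of quasimaps to $\Gr$ with a $\BC^*$-action. Its objects are prestable quasimaps with additional data on the source curve, and the action affects only these data. By Lemma \ref{closed}, the objects coming from $\mathfrak Q_\delta$ form a closed invariant substack. This substack is therefore proper and Deligne--Mumford, and $R\pi_*\mathcal T$ gives it an equivariant perfect obstruction theory over the same smooth stack of decorated curves.

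Its fixed loci are the intersections with Zhou's fixed loci. They consist of the spaces on the two sides of the wall, and of loci where a quasimap is glued to rational tails which are fixed points of the graph space. Admissibility and the degree can be read off component by component, so our tails are parametrized by the schemes $\sF_{\delta_i}$.

In \cite[Sections 6 and 7]{Z}, the obstruction theory of the quasimap enters only through its splitting at the nodes of these tails, which is \eqref{eq:split}. After the splitting, a tail contributes the corresponding coefficient of $\sV(0,z)$, by the definition of $\sV$. The rest of the residue computation involves only classes pulled back from the stacks of decorated curves, and is unchanged. Crossing the finitely many walls gives the formula.
\end{proof}

\subsection{Polynomiality}
In this subsection, $\tau=\sum\tau_ia_i$ may be formed from any finite list of elements of $\BD$ of pure parity. We call a series in $Q,q$ and other formal variables \emph{polynomial in $z$} if each of its coefficients is.

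\begin{prop}\label{cone}
There is a series $u(\tau)\equiv\tau(\CI_n)\bmod\Lambda_+$ such that, for all $m\geq0$ and $i_1,\dots,i_m$, the series
\[
\sS(u(\tau),z)^{-1}\,(z\partial_{\tau_{i_1}})\cdots(z\partial_{\tau_{i_m}})\,\sV(\tau,z)
\]
is polynomial in $z$.
\end{prop}

\begin{proof}
Introduce $t=\sum t_i\phi_i$ and the series
\begin{multline*}
J(t,\tau,z)=\sV(\tau,z)\\
+e^{\tau(\CI_n)/z}\Bigg(\frac tz+\sum_{k,\delta}\frac{Q^\delta}{k!}\,
\ev_{0*}\Big(\frac{e^{\pi_*\tau(\CI)}\prod_{i=1}^k\ev_i^*t}{z(z-\psi_0)}\cap[\sQ_{k+1}(\delta)]^\vir\Big)\Bigg).
\end{multline*}
The sum is over $k\geq1$ with $(k,\delta)\neq(1,0)$, and $\pi_*$ is integration along the universal curve. We have
\begin{equation}\label{eq:leading}
J(0,\tau,z)=\sV(\tau,z),\qquad J\equiv e^{(t+\tau(\CI_n))/z}\bmod\Lambda_+.
\end{equation}

\smallskip\noindent\emph{Step 1: localization.}
Let $\omega_0,\omega_\infty$ be the equivariant classes of $0,\infty\in\BP^1$, pulled back by $\varphi$. Take copies $s,s'$ of $t$ and $\sigma,\sigma'$ of $\tau$, and put
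\[
\tilde t=t+\omega_0s+\omega_\infty s',\qquad \tilde\tau=\tau+\omega_0\sigma+\omega_\infty\sigma'.
\]
We claim that
\begin{multline}\label{eq:glue}
\sum_{k,\delta}\frac{Q^\delta}{k!}\int_{[\QG_k(\delta)]^\vir}e^{\pi_*\tilde\tau(\CI)}\prod_{i=1}^k\ev_i^*\tilde t\\
=\Big(J(t+zs,\tau+z\sigma,z),\ J(t-zs',\tau-z\sigma',-z)\Big).
\end{multline}

At a fixed point, $Z$ is constant over $\BP^1\setminus\{0,\infty\}$. There are no unmarked rational tails, so over $0$ we find exactly one of the following:
\begin{enumerate}
\item an unmarked smooth point, described by some $\sF_{\delta_0}$;
\item a marking;
\item a subcurve, described by some $\sQ_{k_0+1}(\delta_0)$ with $k_0\geq1$.
\end{enumerate}
The same holds over $\infty$, and each fixed locus is the fibre product of its two halves over $X$.

The virtual class of a fixed locus is the Gysin pullback, along the diagonal of $X$, of the product of the virtual classes of the halves. At nodes, this follows from \eqref{eq:split}. On the parametrized component, it follows from the fixed part of the Mayer--Vietoris triangle of the two affine charts, since the fixed part of $R\Gamma(\BP^1\setminus\{0,\infty\},\mathcal T)$ is $T_X$. The virtual normal bundle is likewise a sum of contributions from $0$ and $\infty$. In the three cases, the contribution of $0$ has Euler class
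\[
\mathrm e(N^\vir),\qquad z,\qquad z(z-\psi_0).
\]

The class $\pi_*\tilde\tau(\CI)$ is a sum over the parametrized component and the attached subcurves. By localization on $\BP^1$, the parametrized component gives
\[
\frac{(\tau+z\sigma)(\CI|_{S\times0})}{z}+\frac{(\tau-z\sigma')(\CI|_{S\times\infty})}{-z}.
\]
In cases (2) and (3), $\CI|_{S\times0}$ is the pullback of $\CI_n$. A subcurve over $0$ gives $\pi_*(\tau+z\sigma)(\CI)$, and a marking over $0$ gives $t+zs$. The three cases therefore add up to $J(t+zs,\tau+z\sigma,z)$. The computation at $\infty$ is the same with $z$ replaced by $-z$. Virtual localization \cite{GP} now proves \eqref{eq:glue}.

\smallskip\noindent\emph{Step 2: a lattice.}
Let $R$ be the ring of series over $\Lambda$ in $t,\tau$ which are polynomial in $z$. Let $R'$ be the analogous ring with Laurent polynomial coefficients. By \eqref{eq:leading}, the series $f_i=z\partial_{t_i}J$ have constant terms $\phi_i$, so they form a basis of $H\otimes R'$. Let $M$ be their $R$-span.

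The graph spaces are proper, so the left side of \eqref{eq:glue} is polynomial in $z$. Expand the right side in $s,\sigma,s'$. If $g$ is obtained from $J$ by applying any monomial in the operators $z\partial_{t_i}$, $z\partial_{\tau_i}$, we find
\[
(g(z),f_j(-z))\in R\quad\text{for all }j.
\]
In particular, the matrix $(f_i(z),f_j(-z))$ has entries in $R$. It is invertible over $R$, because its constant term is the Poincar\'e pairing. Hence the coordinates of $g$ in the basis $\{f_i\}$ lie in $R$. We conclude that $J\in M$, and that $M$ is preserved by all $z\partial_{t_i}$ and $z\partial_{\tau_i}$.

\smallskip\noindent\emph{Step 3: eliminating $\tau$.}
A matrix over $R'$ with constant term $1$ factors uniquely as a matrix $1+O(z^{-1})$ times an invertible matrix over $R$. The factors are found coefficient by coefficient, by separating negative from nonnegative powers of $z$. Applying this to the matrix with columns $f_i$, we get
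\[
M=\mathsf L\cdot(H\otimes R),\qquad \mathsf L=1+O(z^{-1}).
\]
Define $u=u(t,\tau)$ by $\mathsf L(1)=1+u/z+O(z^{-2})$. By \eqref{eq:leading}, $u\equiv t+\tau(\CI_n)\bmod\Lambda_+$. So we may use $(u,\tau)$ as coordinates in place of $(t,\tau)$.

For a coordinate vector field $\partial$ of the new system, put $A_\partial=z\mathsf L^{-1}\partial\mathsf L$. It has no negative powers of $z$, since $z\partial$ preserves $M$. It has no positive powers, since $\mathsf L=1+O(z^{-1})$. The coefficient of $z^{-2}$ in the identity $\mathsf L^{-1}[\partial,\partial']\mathsf L=0$ then reads $[A_\partial,A_{\partial'}]=0$. Moreover, $A_\partial(1)=\partial u$. Writing $u=\sum u_j\phi_j$, we obtain
\[
A_{\partial_{\tau_i}}\phi_j=A_{\partial_{\tau_i}}A_{\partial_{u_j}}(1)=\pm A_{\partial_{u_j}}A_{\partial_{\tau_i}}(1)=0.
\]
Thus $\mathsf L$ is a function of $u$ alone, and it can be computed at $\tau=0$.

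\smallskip\noindent\emph{Step 4: identifying $\mathsf L$.}
At $\tau=0$, the matrix with columns $f_i$ is given by \eqref{eq:S}, with $\sQ_{k+2}(\delta)$ in place of the space of stable maps and $t$ in place of $u$. It has the form $1+O(z^{-1})$, so it equals $\mathsf L$. By Theorem \ref{wall}, it is the Gromov--Witten operator \eqref{eq:S} with $u$ replaced by the descendent insertion
\[
t+\sum_{\delta\neq0}Q^\delta\mu_\delta(-\psi).
\]
The Dijkgraaf--Witten relation \cite{DW,Gi2} states that the genus $0$ two-point functions at a descendent insertion equal those at a suitable primary insertion $v$. Hence $\mathsf L=\sS(v,z)$. The first identity in \eqref{eq:Sprop} forces $v=u$.

By Step 3, $M=\sS(u(t,\tau),z)\cdot(H\otimes R)$ for all $t$ and $\tau$. By Step 2, this module contains $(z\partial_{\tau_{i_1}})\cdots(z\partial_{\tau_{i_m}})J$, the derivatives being taken at fixed $t$. Setting $t=0$ proves the proposition.
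\end{proof}

\section{Universality}

\subsection{Evaluating the vertex}
For data $\mathbf n,\boldsymbol\beta$ as in Definition \ref{def:I}, the nested Hilbert scheme
\[
\iota\colon S^{[\mathbf n]}_{\boldsymbol\beta}\hookrightarrow B
\]
is the locus where $E_0\subseteq E_1\subseteq\dots\subseteq E_r$ as subsheaves of $\CO$.

\begin{thm}[\cite{GSY}, {\cite[Theorem 5.6]{GT}}]\label{GT}
The scheme $S^{[\mathbf n]}_{\boldsymbol\beta}$ has a perfect obstruction theory with virtual tangent class
\begin{equation}\label{eq:nested}
\chi(\CO,\CO)-\sum_{j=0}^r\chi(E_j,E_j)+\sum_{j=1}^r\chi(E_{j-1},E_j).
\end{equation}
Its virtual class satisfies
\[
\iota_*\big[S^{[\mathbf n]}_{\boldsymbol\beta}\big]^\vir
=\prod_{j=1}^r\cc_{n_{j-1}+n_j}(\mathsf{CO}_j)\cap\prod_{j=0}^r[\Hilb_{n_j}(S)]\times\prod_{j=1}^r[S_{\beta_j}]^\vir.
\]
\end{thm}

\begin{prop}\label{evaluating}
We have $\sV(\tau,z)=I(\tau,z)$.
\end{prop}

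\begin{proof}
The coordinate $x$ on $\BP^1\setminus\{\infty\}$ has weight $\ft^{-1}$. A family of points of $\sF_\delta$ over a connected base is a graded ideal
\[
\bigoplus_{j\geq0}E_jx^j\subset\CO[x],\qquad E_0\subseteq E_1\subseteq\cdots,
\]
with each $\CO/E_j$ flat over the base and of relative dimension at most one. Let $r$ be the index at which the chain stabilizes. Then $E_r$ is the pullback of $\CI_n$ by $\ev_\infty$.

The double dual of $E_j$ is invertible \cite[Lemma 6.13]{Ko}. So $E_j$ is the product of the ideal of a relative Cartier divisor and the ideal of a flat family of $n_j$ points. The fibrewise nonzero maps $E_{j-1}^{\vee\vee}\to E_j^{\vee\vee}$ define relative divisors $\cD_j$. This identifies $\sF_\delta$ with a disjoint union of the schemes $S^{[\mathbf n]}_{\boldsymbol\beta}$. The $x$-torsion of $\CO_Z$ is $\bigoplus_{j<r}(E_r/E_j)x^j$, so Riemann--Roch gives the degree \eqref{eq:degree}. With $E_{-1}=0$, we also have
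\[
\CI|_{S\times0}=\sum_{j=0}^r(E_j-E_{j-1})\,\ft^{-j}=F.
\]

By $K$-theoretic localization on $\BP^1$, the virtual tangent class of $\QG_0(\delta)$ restricts to
\[
\chi(\CO,\CO)-\frac{\chi(F,F)}{1-\ft^{-1}}-\frac{\chi(E_r,E_r)}{1-\ft}
=\chi(\CO,\CO)-\chi(E_r,E_r)+\frac{\chi(E_r,E_r)-\chi(F,F)}{1-\ft^{-1}}.
\]
Substituting $F=E_r-(1-\ft^{-1})G$ turns the last fraction into \eqref{eq:vertex}. Hence $N^\vir=\iota^*N$.

Put $G_j=E_r-E_j$, so that $G_r=0$. The weight zero part of \eqref{eq:vertex} is
\[
\chi(E_r,G_0)+\sum_{j=0}^{r-1}\chi(G_j,G_{j+1}-G_j)=\sum_{j=0}^{r-1}\chi(E_j,E_{j+1}-E_j).
\]
The fixed part of the virtual tangent class is therefore \eqref{eq:nested}. The virtual class of a projective scheme depends on the obstruction theory only through its $K$-class \cite[Theorem 4.6]{Si}. So $[\sF_\delta]^\vir$ is the sum of the classes in Theorem \ref{GT}. The integrand in $\sV$ is pulled back from $B$, and the projection formula gives \eqref{eq:I}. Data for which the nested Hilbert scheme is empty contribute zero to both sides.
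\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The matrix $\sI$ has constant term $1$, so its factorization exists and is unique. By Propositions \ref{cone} and \ref{evaluating}, the matrix $\sS(u(\tau),z)^{-1}\sI$ is polynomial in $z$. Uniqueness gives $\sI_-=\sS(u(\tau),z)$, and \eqref{eq:Sprop} shows that the two definitions of $u(\tau)$ agree. Finally, $u(\tau)\equiv\sum\tau_i\phi_i\bmod\Lambda_+$, so the change of variables is invertible.
\end{proof}

The quantum cohomology ring can also be described without factorizing. For $a\in\BD$, let $I_a$ be the series \eqref{eq:I} with the additional factor $a(F)$ in the integrand.

\begin{cor}\label{presentation}
The series $(I_a(\tau,z),I(\tau,-z))$ is polynomial in $z$. Let $\langle a\rangle$ be its value at $z=0$, extended linearly over $\Lambda[\![\tau]\!]$. Then there is a ring isomorphism
\[
\big(H\otimes\Lambda[\![\tau]\!],\ \star_{u(\tau)}\big)\ \cong\
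\frac{\BD\otimes\Lambda[\![\tau]\!]}{\{a\mid\langle aa'\rangle=0\text{ for all }a'\in\BD\}}.
\]
\end{cor}

\begin{proof}
Propositions \ref{cone} and \ref{evaluating} allow us to add any finitely many elements to the list defining $\tau$. Then $z\partial_aI_{a'}=I_{aa'}$, and $I_a=\sS(u,z)P_a(z)$ with $P_a$ polynomial in $z$. By \eqref{eq:Sprop},
\[
P_{aa'}=z\partial_aP_{a'}+(\partial_au)\star P_{a'}.
\]
Set $z$ and the added variables to zero. Since $P_1(0)$ is a unit, the map $\kappa(a)=\partial_au$ is a ring homomorphism, and $P_a(0)=\kappa(a)\star P_1(0)$. It is surjective because $u(\tau)$ is an invertible change of variables. Again by \eqref{eq:Sprop},
\[
(I_a(z),I(-z))=(P_a(z),P_1(-z)),\qquad\text{so}\qquad\langle a\rangle=\big(\kappa(a),P_1(0)\star P_1(0)\big).
\]
The Poincar\'e pairing is nondegenerate, so the kernel of $\kappa$ is the stated ideal.
\end{proof}

\subsection{Evaluating the $I$-function}
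\begin{proof}[Proof of Corollary \ref{universality}]
By Theorem \ref{main}, it suffices to compute $I$ in the Nakajima basis from the stated data. Apply Grothendieck--Riemann--Roch along $S$, and decompose $\ch(\CI_{n_j})$ and $\cc_1(\CO(\cD_j))$ into K\"unneth components. Each coefficient of the integrand in \eqref{eq:I} becomes a polynomial in the classes $a(\CI_{n_j})$ and in the classes $h,\xi_a$ on the factors $S_{\beta_j}$. This polynomial depends only on $\mathbf n$, $\boldsymbol\beta$, the ring $H^*(S)$ and the Todd class of $S$. The Todd class is determined by $K_S$ and the Euler characteristic. The integrals over $[S_{\beta_j}]^\vir$ are the invariants \eqref{eq:SW}.

It remains to treat the Hilbert schemes of points. The space $\bigoplus_mH^*(\Hilb_m(S))$, with its pairing and its fundamental classes, is the Fock space of $H^*(S)$. Let $\mathfrak q_k(\alpha)$ be the Nakajima operators. Let $\mathfrak d$ be multiplication by $D$, and $\mathfrak G(\gamma)$ multiplication by $\int_S\gamma\,\mathrm{td}(S)\,\ch(\CO-\CI_m)$.

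Lehn \cite{Le} expresses $[\mathfrak d,\mathfrak q_k(\alpha)]$ in terms of the oriented ring $H^*(S)$ and $K_S$. He also shows that $\mathfrak d$ and the operators $\mathfrak q_1(\alpha)$ generate the Fock space from the vacuum. The operator $\mathfrak G(\gamma)$ kills the vacuum, commutes with $\mathfrak d$, and satisfies
\[
[\mathfrak G(\gamma),\mathfrak q_1(\alpha)]=\exp(\mathrm{ad}\,\mathfrak d)\,\mathfrak q_1(\gamma\alpha)
\]
by \cite{LQW}. These relations compute multiplication by every $a(\CI_m)$ in the Nakajima basis. This proves the first statement.

A diffeomorphism as in the second statement preserves the oriented ring and $K_S$. By \cite{ChK}, it preserves the invariants \eqref{eq:SW} up to one overall sign, coming from the homology orientation. The sign is positive, because the invariant of $\beta=0$ is $1$ on both surfaces.
\end{proof}

\subsection{Surfaces of general type}
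\begin{proof}[Proof of Corollary \ref{generaltype}]
The oriented cohomology ring determines $p_g$ and $\chi(\CO_S)$. If $p_g>0$, the only nonzero invariants \eqref{eq:SW} are $1$ for $\beta=0$ and $(-1)^{\chi(\CO_S)}$ for $\beta=K_S$, by \cite{DKO,ChK}.

If $p_g=0$, then $b_1=0$. For effective $\beta$, the scheme $S_\beta$ is a projective space with obstruction bundle $H^1(S,\beta)\otimes\CO(1)$. So $[S_\beta]^\vir$ is the class of a linear subspace of dimension $\beta(\beta-K_S)/2$. We must decide which classes with $\beta^2\geq K_S\beta$ are effective.

If such a class is effective, then $K_S\beta\geq0$, and the Hodge index theorem gives $\beta=0$ or $K_S\beta\geq K_S^2$. If it is not effective, then $K_S-\beta$ is effective by Riemann--Roch. The same argument applied to $K_S-\beta$ gives $\beta=K_S$ or $K_S\beta\leq0$. Hence a class with $\beta^2\geq K_S\beta$ is effective precisely when
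\[
\beta=0,\qquad\text{or}\qquad K_S\beta>0\ \text{ and }\ \beta\neq K_S.
\]
In both cases the Seiberg--Witten invariants are determined by the oriented ring and $K_S$, and Corollary \ref{universality} gives the first statement.

Now let $K_S$ be ample and $n\geq2$. The genus $0$ classes in $H^*(\Mbar_{0,k})$ are determined by the genus $0$ invariants, since the boundary strata span the homology of $\Mbar_{0,k}$. For $g\geq1$ and $\beta\neq0$, the space $\Mbar_{g,0}(X,\delta)$ is empty or has virtual dimension
\[
(1-g)(2n-3)-K_S\beta<0.
\]
Its virtual class vanishes, and so do its pullbacks to the spaces with markings. The remaining classes have $\beta=0$. By \cite{NT}, they are universal polynomials in the integrals over $S$ of products of the Nakajima weights, $\cc_1(S)$ and $\cc_2(S)$.
\end{proof}

\subsection{Pencils on a rigid curve}
We close by comparing the first non-extremal term of \eqref{eq:I} with a classical count. Suppose that $p_g=b_1=0$ and $\beta^2=K_S\beta$, and that $|\beta|$ consists of a single smooth connected curve $\Gamma$ of genus $g$. The lowest power of $q$ accompanying $Q^\beta$ comes from
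\[
r=1,\qquad n_0=0,\qquad\delta=(\beta,1-g-n).
\]
Here $\mathsf{CO}_1=\CO(\Gamma)^{[n]}$, whose top Chern class is the class of $\mathrm{Sym}^n\Gamma\subset X$. On this locus $G=\CO_\Gamma(-Z)$, and Serre duality gives
\[
N=-\ft\,\chi(G,\CO(-\Gamma))=\ft\,R\Gamma(\CO_\Gamma(Z)).
\]
The degree $\delta$ is not a sum of two nonzero degrees. Choose $a_1=1$, so that $I$ is the first column of $\sI$. The coefficient of $Q^\delta z^{-2}$ in Theorem \ref{main}, at $\tau=0$, then reads
\[
\ev_*[\Mbar_{0,1}(X,\delta)]^\vir=\cc_{g-n+1}\big(-R\Gamma(\CO_\Gamma(Z))\big)\cap[\mathrm{Sym}^n\Gamma].
\]
This is the Porteous class of the divisors of degree $n$ on $\Gamma$ which move in a pencil. For $g=2n-2$, it recovers Castelnuovo's count of $\frac{(2n-2)!}{n!\,(n-1)!}$ pencils.

\begin{thebibliography}{CKM}

\bibitem[ChK]{ChK} H.-L. Chang and Y.-H. Kiem, \emph{Poincar\'e invariants are Seiberg--Witten invariants}, Geom. Topol. 17 (2013).

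\bibitem[CK1]{CK1} I. Ciocan-Fontanine and B. Kim, \emph{Wall-crossing in genus zero quasimap theory and mirror maps}, Algebr. Geom. 1 (2014).

\bibitem[CK2]{CK2} I. Ciocan-Fontanine and B. Kim, \emph{Big $I$-functions}, Adv. Stud. Pure Math. 69 (2016).

\bibitem[CKM]{CKM} I. Ciocan-Fontanine, B. Kim and D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).

\bibitem[CG]{CG} T. Coates and A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem[DW]{DW} R. Dijkgraaf and E. Witten, \emph{Mean field theory, topological field theory, and multi-matrix models}, Nuclear Phys. B 342 (1990).

\bibitem[DKO]{DKO} M. D\"urr, A. Kabanov and Ch. Okonek, \emph{Poincar\'e invariants}, Topology 46 (2007).

\bibitem[EGL]{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).

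\bibitem[GSY]{GSY} A. Gholampour, A. Sheshmani and S.-T. Yau, \emph{Nested Hilbert schemes on surfaces: virtual fundamental class}, Adv. Math. 365 (2020).

\bibitem[GT]{GT} A. Gholampour and R. P. Thomas, \emph{Degeneracy loci, virtual cycles and nested Hilbert schemes II}, Compos. Math. 156 (2020), arXiv:1902.04128.

\bibitem[Gi1]{Gi1} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996).

\bibitem[Gi2]{Gi2} A. Givental, \emph{Symplectic geometry of Frobenius structures}, in Frobenius manifolds, Aspects Math. E36, Vieweg, 2004.

\bibitem[Gr]{Gr} T. Graber, \emph{Enumerative geometry of hyperelliptic plane curves}, J. Algebraic Geom. 10 (2001).

\bibitem[GP]{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).

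\bibitem[Le]{Le} M. Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. 136 (1999).

\bibitem[LW]{LW} J. Li and B. Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).

\bibitem[LQW]{LQW} W.-P. Li, Z. Qin and W. Wang, \emph{Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces}, Math. Ann. 324 (2002).

\bibitem[MO]{MO} D. Maulik and A. Oblomkov, \emph{Quantum cohomology of the Hilbert scheme of points on $A_n$-resolutions}, J. Amer. Math. Soc. 22 (2009).

\bibitem[MPT]{MPT} D. Maulik, R. Pandharipande and R. P. Thomas, \emph{Curves on K3 surfaces and modular forms}, J. Topol. 3 (2010).

\bibitem[N1]{N1} D. Nesterov, \emph{On the Hilbert--Chow crepant resolution conjecture}, arXiv:2601.03036.

\bibitem[N2]{N2} D. Nesterov, \emph{Quasimaps to moduli spaces of sheaves}, arXiv:2111.11417.

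\bibitem[NT]{NT} D. Nesterov and H.-H. Tseng, \emph{Universality of $\mathsf{CohFT}$ of $\Hilb_n(S)$}, arXiv preprint, October 2026.

\bibitem[Ob]{Ob} G. Oberdieck, \emph{Gromov--Witten invariants of the Hilbert schemes of points of a K3 surface}, Geom. Topol. 22 (2018).

\bibitem[OPi]{OPi} G. Oberdieck and A. Pixton, \emph{Quantum cohomology of the Hilbert scheme of points on an elliptic surface}, arXiv:2312.13188.

\bibitem[OPa]{OPa} A. Okounkov and R. Pandharipande, \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. 179 (2010).

\bibitem[PT]{PT} R. Pandharipande and H.-H. Tseng, \emph{Higher genus Gromov--Witten theory of $\mathsf{Hilb}^n(\BC^2)$ and CohFTs associated to local curves}, Forum Math. Pi 7 (2019).

\bibitem[Si]{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Aspects Math. E36, Vieweg, 2004.

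\bibitem[Z]{Z} Y. Zhou, \emph{Quasimap wall-crossing for GIT quotients}, Invent. Math. 227 (2022), arXiv:1911.02745.

\end{thebibliography}

\end{document}
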